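\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Cov}{Cov}

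\title[Global rigidity for generalised interval exchange transformations]{Global rigidity for generalised interval exchange transformations in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T_0$ be a typical interval exchange transformation with $d$ intervals, of any genus $g$. We prove that for $r\geq 3$ the $\cC^r$-generalised interval exchange transformations with vanishing boundary which are topologically conjugate to $T_0$ form a closed $\cC^1$-submanifold of codimension $(d-1)+(g-1)$. We also prove that the conjugacy is of class $\cC^{1+\delta}$ as soon as $r>2$. This establishes two conjectures of Marmi, Moussa and Yoccoz. The description of the $\cC^1$-conjugacy class also holds for hyperbolic periodic $T_0$. A key step is to show that every positive Lyapunov exponent of the Kontsevich--Zorich cocycle below the first produces wandering intervals.
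\end{abstract}

\maketitle

\section{Introduction}

By the work of Arnol'd and Herman \cite{Arnold,Herman}, a smooth circle diffeomorphism with typical rotation number is smoothly conjugate to a rotation, and the diffeomorphisms with that rotation number form a hypersurface. These are statements about flows on the torus. In higher genus the first-return maps of flows are generalised interval exchange transformations (GIETs), and standard interval exchange transformations (IETs) take the place of rotations.

\begin{question}
Let $T_0$ be a typical IET. What is the shape of its conjugacy class among smooth GIETs? Is a topological conjugacy to $T_0$ automatically differentiable?
\end{question}

\paragraph*{\bf Ergodic theory}
The work of Forni \cite{Forni1,Forni2} and Marmi--Moussa--Yoccoz \cite{MMY05} on the cohomological equation suggests an answer. A GIET $T$ which is $\cC^1$-conjugate to $T_0$ has vanishing \emph{boundary}, an invariant computed from the derivatives of $T$ at its singularities. Prescribing its rotation number should impose $d-1$ more conditions, where $d$ is the number of intervals. Finally the Birkhoff sums of $\log \D T$ are bounded. This should impose one condition for each of the exponents $\theta_2,\dots,\theta_g$ of the Kontsevich--Zorich cocycle, where $g$ is the genus.

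Marmi, Moussa and Yoccoz accordingly made two conjectures about $\cC^4$ deformations of almost every $T_0$ \cite[\S1.2]{MMY12}. Their Problem 1 is that the local $\cC^1$-conjugacy class is a $\cC^1$-submanifold of codimension $(d-1)+(g-1)$. Their Problem 2 is that topological conjugacy implies $\cC^1$-conjugacy.

\vspace{2mm}
\paragraph*{\bf Main results}
We prove both conjectures. Fix any irreducible combinatorics, and let $\cX^r_0$ be the Banach manifold of $\cC^r$-GIETs with vanishing boundary ($r$ is a real number). In Section~\ref{shadows} we define a Diophantine condition which we call \emph{tameness}. Almost every IET is tame, and so is every hyperbolic periodic IET.

\begin{thm}\label{manifold}
Let $T_0$ be a tame IET and $r\geq3$. The set $\cK$ of all $T\in\cX_0^r$ which are $\cC^1$-conjugate to $T_0$ is a closed embedded $\cC^1$-submanifold of $\cX^r_0$ of codimension $(d-1)+(g-1)$. The conjugacy depends continuously on $T\in\cK$ in the $\cC^1$-topology.
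\end{thm}

\begin{thm}\label{rigidity}
For almost every IET $T_0$ and every $r>2$, if $T\in\cX_0^r$ is topologically conjugate to $T_0$ then the conjugacy $h$ is a $\cC^{1+\delta}$-diffeomorphism. The exponent $\delta>0$ and a bound for $\|\log \D h\|_{\cC^\delta}$ depend only on $T_0$, $r$ and a bound for $\|\log\D T\|_{\cC^{r-1}}$.
\end{thm}

Neither theorem assumes that $T$ is close to $T_0$. Together they show that for almost every $T_0$ the whole topological conjugacy class in $\cX^3_0$ is a properly embedded submanifold; compare \cite[Problem 3]{MMY12}. Problem 1 was phrased for simple deformations, and we deduce that form in \S\ref{simple}.

The range $r>2$ in Theorem~\ref{rigidity} cannot be extended to $r=2$, already for $d=2$ \cite{HS}. We do not decide whether $\cK$ is of class $\cC^1$ when $2<r<3$.

\vspace{2mm}
\paragraph*{\bf Wandering intervals}
Denjoy's theorem fails in higher genus. Theorem~\ref{rigidity} rests on the following substitute, in which the boundary is arbitrary.

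\begin{thm}\label{denjoy}
For almost every IET $T_0$ the following holds. Let $T$ be a $\cC^1$-GIET with the rotation number of $T_0$ such that $\log\D T$ has bounded variation. Then $T$ is topologically conjugate to $T_0$ if and only if $\|\log \D T^j\|_\infty=O(j^\epsilon)$ for every $\epsilon>0$.

In particular, an affine $T$ has a wandering interval whenever its vector of log-slopes has a positive Lyapunov exponent.
\end{thm}

\paragraph*{\bf Previous work on generalised interval exchange transformations}
Local $\cC^k$-conjugacy classes for $k\geq2$ were described in \cite{MMY12}. Ghazouani \cite{Gh} proved the local form of Theorem~\ref{manifold} in class $\cC^3$, for hyperbolic periodic $T_0$ with one singularity. Goncharuk, Gorbovickis and Yampolsky \cite{GGY} recently constructed local analytic submanifolds of analytic GIETs when $T_0$ is of bounded type and uniformly hyperbolic. They also allow a small non-zero boundary, which we do not. Both results concern a set of $T_0$ of measure zero.

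Ghazouani and Ulcigrai proved Theorem~\ref{rigidity} in genus two ($d=4,5$) in class $\cC^3$ \cite{GU}, with H\"older regularity of $\D h$ in \cite{GU2}; see \cite{BT} for related results with non-zero boundary. In higher genus they reduced it to a problem on wandering intervals of affine maps. Such intervals were constructed in periodic cases in \cite{CG,BHM}, and for almost every $T_0$ in \cite{MMY10}, provided the log-slopes grow with exponent $\theta_2$. What is new in Theorem~\ref{denjoy} is the case of $\theta_3,\dots,\theta_g$. For its ``if'' part see \cite{GU,TU}.

\vspace{2mm}
\paragraph*{\bf Strategy of the proof}
\begin{enumerate}
\item Following \cite{MMY05,Gh,GU}, we shadow the renormalisations of $\log\D T$ by the orbit of an unstable vector of the cocycle.
\item Suppose this vector is non-zero. As in \cite{CG,BHM,MMY10}, we want its Birkhoff sums to fall off quickly from their maximum in each Rokhlin tower. Our main observation is that only $e^{o(n)}$ floors of level $n$ can be the maximum for some vector, and that they are determined by the first $n$ steps of renormalisation. A near tie between two of them forces an exponentially unlikely behaviour of the following steps. A union bound then excludes all near ties.
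\item If the vector is zero, a coupling argument shows that the non-linearity equidistributes exponentially fast. This gives Theorem~\ref{rigidity}.
\item The same equidistribution estimate shows that the linearised conjugacy equation is Fredholm for a weak norm. A finite-dimensional reduction then gives Theorem~\ref{manifold} at every point of $\cK$. The idea of combining Lipschitz estimates in a weak norm with bounds in a strong one is taken from \cite{Gh}.
\end{enumerate}

\section{Generalised interval exchange transformations}

The standard facts recalled here can be found in \cite[\S\S2--3]{MMY12} and \cite{Yoccoz}.

\subsection{Basic definitions}
Fix an irreducible pair $\pi$ of orderings of $\{1,\dots,d\}$. A $\cC^r$-GIET is a bijection $T$ of $[0,1)$, together with a partition into intervals $I_\alpha=[u_\alpha,u_\alpha+\lambda_\alpha)$, such that $T|_{I_\alpha}$ extends to an increasing $\cC^r$-diffeomorphism between closed intervals. The $I_\alpha$ and the $T(I_\alpha)$ are ordered according to $\pi$. The suspension has genus $g$ and $s$ marked points, with $d=2g+s-1$. ``Almost every IET'' refers to Lebesgue measure on the open simplex $\Delta$ of lengths.

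A conjugacy from $T_0$ to $T$ is an increasing homeomorphism $h$ of $[0,1]$ which matches the labelled partitions and satisfies $T\circ h=h\circ T_0$. Our $T_0$ will have no connection, so all its forward orbits are dense and $h$ is unique.

\emph{Piecewise} regularity means regularity on each $I_\alpha$, up to the endpoints. We write $\Lip f$ for the largest of the Lipschitz constants of $f$ on the $I_\alpha$, $\Var f$ for the sum of its variations on them, and $\|f\|_{BV}=\|f\|_\infty+\Var f$. Vectors of $\R^d$ are regarded as piecewise constant functions.

The boundary $\partial f\in\R^s$ of a piecewise continuous function has one coordinate for each marked point. It is the sum of the values of $f$ at the right ends of the $I_\alpha$ belonging to that point, minus the same sum for left ends. Thus the coordinates add up to $\int\D f$ if $f$ is piecewise $\cC^1$. By \cite[Proposition 3.2]{MMY12}, $\partial(\psi\circ T-\psi)=0$ for $\psi\in\cC^0([0,1])$, and
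$$H=\R^d\cap\ker\partial$$
is the usual rational symplectic subspace of dimension $2g$. It contains an integer vector $v_0$ with positive entries (the heights of a suspension). The boundary of $T$ is $\partial\log\D T$.

\subsection{The moduli space and coordinates}\label{coordinates}
Put $p_\alpha(y)=\log\D T(u_\alpha+\lambda_\alpha y)$. The pair $(\lambda,p)$ determines $T$, and
$$\cX^r_0=\Big\{(\lambda,p)\in\Delta\times P:\ \sum_\alpha\lambda_\alpha\int_0^1e^{p_\alpha}=1\Big\},\qquad P=\{p\in\cC^{r-1}([0,1])^d:\partial p=0\}.$$
This is a smooth hypersurface of $\Delta\times P$, as one sees by moving $p$ along $v_0$. These coordinates are smoothly equivalent to those of \cite{Gh}. When $s=1$ the condition $\partial p=0$ says that the total non-linearity vanishes.

\subsection{Renormalisation and dynamical partitions}
The \emph{rotation number} of a GIET without connection is its infinite Rauzy--Veech path. Suppose that the path of $T_0$ has been cut into consecutive loops based at $\pi$, and let $T$ have the same path. After $n$ loops we obtain the first-return map $T_n$ of $T$ to an interval $I^n=\bigsqcup_\alpha I^n_\alpha$ with left endpoint $0$, with return times $q^n_\alpha$.

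The \emph{floors} $T^jI^n_\alpha$, $0\leq j<q_\alpha^n$, form the \emph{tower} $(n,\alpha)$. The floors of level $n$ partition $[0,1)$, in a pattern which depends only on the path. Let $b_n:[0,1)\to I^n$ be the projection down the towers: $b_n(T^jx)=x$ for $x\in I^n_\alpha$ and $0\leq j<q^n_\alpha$.

There is a monotone semi-conjugacy from $T$ to $T_0$ which maps closed floors onto closed floors. Hence \emph{$T$ is conjugate to $T_0$ if and only if the maximal length of a floor of level $n$ tends to $0$}. Otherwise $T$ has a wandering interval.

Let $(Z_n)_{\beta\alpha}$ be the number of floors of the tower $(n+1,\beta)$ inside $I^n_\alpha$. Put $B_{m,n}=Z_{n-1}\cdots Z_m$ and $B_{n,m}=B_{m,n}^{-1}$ for $m\leq n$, and $B_n=B_{0,n}$. These matrices act symplectically on $H$. The norm of a matrix is the sum of the absolute values of its entries.

The special Birkhoff sums of $f$ are $S_nf=\sum_{j<q^n_\alpha}f\circ T^j$ on $I^n_\alpha$. We have $S_nv=B_nv$ for $v\in\R^d$, and $\partial S_nf=\partial f$ up to a permutation of coordinates. Cutting an orbit segment into maximal complete passages through towers gives Zorich's inequality
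\begin{equation}\label{zorich}
\Big|\sum_{j<L}f(T^jx)\Big|\leq 2\sum_{n:\ \min_\alpha q^n_\alpha\leq L}\|Z_n\|\,\|S_nf\|_\infty .
\end{equation}

\section{Affine shadows}\label{shadows}

\subsection{The standing assumption}
The next condition is in the spirit of the regular Diophantine condition of \cite{GU}. We set $\|Z_{-1}\|=1$.

\begin{definition}
An IET $T_0$ without connection is \emph{tame} if its path can be cut into loops so that the following hold.
\begin{enumerate}[(a)]
\item All entries of $Z_n$ are at least $2$, $\log\|Z_n\|=o(n)$ and $\log\|B_n\|=O(n)$.
\item There are splittings $H=E^u_n\oplus E^s_n$ into $g$-dimensional spaces with $Z_nE_n^{u,s}=E_{n+1}^{u,s}$, and there is $\theta>0$, with the following property. Let $\Pi_n^u,\Pi^s_n$ be the projections, and put $\Gamma_{k,n}=B_{k,n}\Pi^s_k$ for $k\leq n$ and $\Gamma_{k,n}=-B_{k,n}\Pi_k^u$ for $k>n$. Then for every $\epsilon>0$
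$$\|\Gamma_{k,n}\|\leq C_\epsilon\, e^{\epsilon n-\theta|n-k|}.$$
\item For some $M_0$, the times $n$ at which $\|Z_n\|\leq M_0$ and $\sum_{k\geq0}\|\Gamma_{k,n}\|\|Z_{k-1}\|\leq M_0$ have positive lower density. We call these times \emph{good}.
\end{enumerate}
\end{definition}

A tame IET is uniquely ergodic by Veech's criterion, because some positive matrix occurs infinitely often among the $Z_n$. Call $T_0$ \emph{hyperbolic periodic} if its path is periodic and the matrix of a period has no eigenvalue of modulus one on $H$. Such an IET is tame: cut the path at the multiples of a long enough period.

\subsection{Typical interval exchanges}\label{typical}
We use the following known facts. There is a loop $\gamma_*$ at $\pi$, whose matrix has all entries at least $2$, such that the first-return map $\sigma$ of Rauzy--Veech renormalisation to the simplex $\Delta_*$ of IETs whose path begins with $\gamma_*$ has these properties.
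\begin{enumerate}[(F1)]
\item The map $\sigma$ has countably many branches. They are indexed by loops beginning with $\gamma_*$, they are onto $\Delta_*$, and their domains form a generating partition. There is an ergodic invariant probability $\PP$ equivalent to Lebesgue measure. Conditionally on the first $n$ loops, the law of $\sigma^n\lambda$ has density between $C^{-1}$ and $C$ with respect to $\PP$. The functions $\log\|Z_0^{\pm1}\|$ are integrable. See \cite[\S4]{AGY}.
\item The Lyapunov exponents on $H$ are simple: $\theta_1>\dots>\theta_g>0>\theta_{g+1}>\dots>\theta_{2g}$ \cite{Forni2,AV}.
\item (Twisting, \cite{AV}.) If $\xi\subset H$ is isotropic and $V\subset H$ has complementary dimension, then the matrix of some loop at $\pi$ sends $\xi$ to a complement of $V$.
\end{enumerate}

Put $\Theta_k=\theta_1+\dots+\theta_k$. For $0\leq k\leq g$ let $F_k(\lambda)\subset H$ be the space of vectors with exponent at most $\theta_{k+1}$. It has codimension $k$. It contains the Lagrangian space $F_g$, so its symplectic orthogonal $F_k^\perp$ is isotropic. Oseledets' theorem, including the subexponential decay of angles, gives almost surely
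\begin{equation}\label{oseledets}
\|\Lambda^k(B_{n,n+m}|_H)\|\leq e^{\Theta_km+o(n+m)},\qquad \Jac\big(B_n:H/F_k(\lambda)\to H/F_k(\sigma^n\lambda)\big)=e^{\Theta_kn+o(n)}.
\end{equation}
Since $Z_n$ is positive, $\min_\alpha q^{n+1}_\alpha\geq\max_\alpha q_\alpha^n$. Hence every $q_\alpha^n$, and every entry of $B_nv_0$, is $e^{\theta_1n+o(n)}$.

\begin{lemma}
Almost every IET is tame.
\end{lemma}

\begin{proof}
Take a typical point of the natural extension of $\sigma$. Integrability gives (a). The Oseledets splitting gives (b), with $E^s_0=F_g$ and $\theta=\theta_g/2$. The sum in (c), extended over all $k\in\mathbb Z$, is the value of an almost everywhere finite measurable function at the $n$-th iterate of our point. So the ergodic theorem gives (c) for large $M_0$.

Almost every IET in $\Delta$ reaches a typical point of $\Delta_*$ after an initial loop, which we merge with the next one.
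\end{proof}

From now on $T_0$ is tame, and all constants may depend on it.

\subsection{The shadow of an observable}
Let $T$ have the rotation number of $T_0$, and let $f$ be piecewise continuous. Write $\osc_nf$ for the largest oscillation of $S_nf$ on one of the $I^n_\alpha$, and
$$|f|_t=\|f\|_\infty+\sup_{n\geq0}e^{-tn}\osc_nf\qquad(t\in\R).$$
The floors of a tower are disjoint, so $|f|_0\leq\|f\|_{BV}$. The next lemma is a version of the correction operator of \cite{MMY05} and of the affine shadow of \cite{GU}.

\begin{lemma}\label{shadow}
Let $|t|<\theta$ and $|f|_t<\infty$. If $t<0$, assume $\partial f=0$. There is a vector $Uf\in E^u_0$, linear in $f$ and independent of $t$, such that for all $\epsilon>0$
$$\|Uf\|\leq C_t|f|_t,\qquad\|S_n(f-Uf)\|_\infty\leq C_{t,\epsilon}\,e^{(t+\epsilon)n}|f|_t .$$
At good times, $\|S_n(f-Uf)\|_\infty\leq C|f|_0$. The constants do not depend on $T$. The map $U$ is the identity on $E^u_0$, and $Uf=0$ if $\|S_nf\|_\infty$ grows subexponentially.
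\end{lemma}

\begin{proof}
The function $S_nf$ is within $\osc_nf$ of a vector of $\R^d$. The boundary of this vector, and hence its distance to $H$, is $O(\osc_nf+\|\partial f\|)$. So there is $\omega_n\in H$ with $\|S_nf-\omega_n\|_\infty\leq Ce^{tn}|f|_t$.

Put $e_0=\omega_0$ and $e_k=\omega_k-Z_{k-1}\omega_{k-1}$. Then $\|e_k\|\leq C\|Z_{k-1}\|e^{tk}|f|_t$ and $\omega_n=\sum_{k\leq n}B_{k,n}e_k$. Define
$$Uf=\sum_{k\geq0}B_k^{-1}\Pi^u_ke_k,\qquad\text{so that}\qquad\omega_n-B_nUf=\sum_{k\geq0}\Gamma_{k,n}e_k .$$
The three estimates follow from (a), (b) and (c).

By (b), $\|B_nv\|\geq C^{-1}e^{\theta n}\|v\|$ on $E_0^u$. Thus $Uf$ is the only $v\in E^u_0$ for which $S_n(f-v)$ grows at a rate less than $\theta$. This gives the remaining assertions.
\end{proof}

\section{Estimates}\label{estimates}

In this section $T$ is a $\cC^1$-GIET with the rotation number of $T_0$, and
\begin{equation}\label{apriori}
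\Var\log\D T\leq A,\qquad\|\log\D T_n\|_\infty\leq A\quad\text{for all good }n.
\end{equation}
By Lemma~\ref{shadow} this holds with $A=C\|\log\D T\|_{BV}$ whenever $U(\log\D T)=0$.

\subsection{Distortion bounds and size of dynamical partitions}
Since floors are disjoint, $\D T^j(x)\leq e^A\,\D T^j(y)$ for $x,y\in I^n_\alpha$ and $j\leq q^n_\alpha$. As in \cite{Gh,GU}, this makes the partitions shrink.

\begin{lemma}\label{mesh}
There is $\kappa=\kappa(A)<1$ with the following property. If $n$ is good and $J\subset J'$ are floors of levels $n+1$ and $n$, then $|J|\leq\kappa|J'|$. In particular $T$ is topologically conjugate to $T_0$.
\end{lemma}

\begin{proof}
Write $J'=T^jI^n_\alpha$ and $J=T^jJ_0$. The entries of $Z_n$ are at least $2$, so $I^n_\alpha$ contains another floor $J_1$ of the tower of $J_0$. It is the image of $J_0$ under $T_n^i$ with $|i|\leq M_0$, so $|J_1|\geq e^{-AM_0}|J_0|$. Therefore $|J'|\geq|J|+|T^jJ_1|\geq(1+e^{-A-AM_0})|J|$.
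\end{proof}

\subsection{Exponential equidistribution}
For $m\leq n$ and a function $G$ on $I^m$, define on each $I^n_\beta$
$$L_{m,n}G(x)=\sum_{j<q^n_\beta,\ T^jx\in I^m}G(T^jx)\,\D T^j(x),\qquad L_n=L_{0,n}.$$
These operators are positive, preserve integrals, and satisfy $L_{m,n}L_{l,m}=L_{l,n}$. The conditional expectation given $b_n$, for Lebesgue measure, is $\EE_nG=(L_nG/L_n1)\circ b_n$. In particular $\|\EE_nG\|_{L^1}=\|L_nG\|_{L^1}$.

For $0<a\leq1$, extend $G$ by zero outside $[0,1]$ and put
$$[G]_a=\|G\|_\infty+\sup_{\tau>0}\tau^{-a}\int_\R|G(x+\tau)-G(x)|\,dx .$$
This is controlled by the piecewise $\cC^a$-norm, and $[G]_1\leq C\|G\|_{BV}$. The proof below is Doeblin's coupling argument. A probabilistic treatment of the non-linearity of circle maps goes back to \cite{KS}.

\begin{proposition}\label{mixing}
Assume \eqref{apriori} and $\Lip\log\D T\leq A$. There are $C,c>0$, depending only on $A$ and $a$, such that
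$$\Big\|\EE_nG-\int G\Big\|_{L^1}\leq Ce^{-cn}[G]_a .$$
\end{proposition}

\begin{proof}
Let $\mathcal Q_n(t)$ be the convex cone of positive functions on $I^n$ whose logarithm is $t/|I^n_\alpha|$-Lipschitz on each $I^n_\alpha$. For $x,y\in I^n_\beta$ and $j<q^n_\beta$, bounded distortion gives
$$|T^jx-T^jy|\leq e^A|T^jI^n_\beta|\frac{|x-y|}{|I^n_\beta|},\qquad\text{hence}\qquad|\log\D T^j(x)-\log\D T^j(y)|\leq Ae^A\frac{|x-y|}{|I^n_\beta|}.$$
If $[m,n)$ contains at least $\ell$ good times, Lemma~\ref{mesh} then yields
\begin{equation}\label{cone}
L_{m,n}\mathcal Q_m(t)\subset\mathcal Q_n(e^A\kappa^\ell t+Ae^A).
\end{equation}
Put $t_0=Ae^A+1$ and $t_1=2e^A(t_0+A)$, and fix $\ell$ with $e^A\kappa^\ell t_1\leq1$.

Let $n$ be good and $G\in\mathcal Q_n(t_0)$. Every tower of level $n+1$ visits every $I^n_\alpha$, and $|I^n|\leq M_0e^{AM_0}|I^{n+1}|$. Hence, for some $\zeta=\zeta(A)>0$,
$$L_{n,n+1}G\geq e^{-AM_0}\sum_\alpha\inf_{I^n_\alpha}G\geq\frac{e^{-AM_0-t_0}}{|I^n|}\int G\geq\frac{2\zeta}{|I^{n+1}|}\int G .$$
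Subtract the constant $\zeta|I^{n+1}|^{-1}\int G$ from $L_{n,n+1}G$. This at most doubles the logarithmic derivative, so the result lies in $\mathcal Q_{n+1}(t_1)$. Its integral is $(1-\zeta)\int G$. By \eqref{cone} its images lie in $\mathcal Q(t_0)$ after $\ell$ further good times, and we can start again.

Apply this procedure to $G_1,G_2\in\mathcal Q_0(t_1)$ with equal integrals. The same constants are subtracted from both, so their difference is unaffected. Good times have positive lower density, so $\|L_n(G_1-G_2)\|_{L^1}\leq Ce^{-c_1n}\int G_1$ for some $c_1>0$.

If $G$ is Lipschitz with mean zero, take $G_2=2(\|G\|_\infty+\Lip G)$ and $G_1=G+G_2$. We get $\|\EE_nG\|_{L^1}\leq Ce^{-c_1n}(\|G\|_\infty+\Lip G)$. For a general $G$, the average $G_\tau(x)=\tau^{-1}\int_x^{x+\tau}G$ satisfies $\Lip G_\tau\leq2\|G\|_\infty/\tau$ and $\|G-G_\tau\|_{L^1}\leq\tau^a[G]_a$. Take $\tau=e^{-c_1n/2}$.
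\end{proof}

\section{Construction of wandering intervals}

We now prove Theorem~\ref{denjoy}. We work with $\lambda\in\Delta_*$ and the notation of \S\ref{typical}.

\subsection{Extremal floors}
To the floor $T^jI^n_\alpha$ attach the vector $\bc_j\in\mathbb N^d$ which counts the visits of $I^n_\alpha,\dots,T^{j-1}I^n_\alpha$ to $I_1,\dots,I_d$. The Birkhoff sum of $v\in\R^d$ from the base to this floor is $\langle\bc_j,v\rangle$. The entries of $\bc_j$ add up to $j$, so the floors of a tower have distinct vectors.

Call a floor \emph{extremal} if its vector is a vertex of the convex hull of the vectors of its tower. For every $v$, the maximum of $\langle\bc_j,v\rangle$ over a tower is attained at an extremal floor.

Counting extremal floors is a parametric shortest path problem. We borrow the doubling argument below from that subject; see \cite{Gusfield} for one parameter and \cite{Mulmuley,GR,BFP} for related arguments with several parameters.

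\begin{lemma}\label{extremal}
The number of extremal floors of level $n$ is at most
$$d^2\Big(1+\sum_{k<n}\|Z_k\|^2\Big)^d(1+nd^4)^{d\lceil\log_2n\rceil}=e^{o(n)}.$$
\end{lemma}

\begin{proof}
Form a graph with vertices $(k,\alpha)$, $0\leq k\leq n$. Draw an edge from $(k,\alpha)$ to $(k+1,\beta)$ for each floor of the tower $(k+1,\beta)$ inside $I^k_\alpha$. Give it the weight $\langle\bc,v\rangle$, where $\bc$ is the vector of that floor. Paths from $(k,\alpha)$ to $(l,\beta)$ correspond bijectively to floors of the tower $(l,\beta)$ inside $I^k_\alpha$, and vectors add along paths. So distinct paths with the same ends have distinct weights, as linear forms in $v$.

Call $[i2^t,\min((i+1)2^t,n)]$ a block of order $t$. For each $t$ we construct finitely many disjoint open convex regions, with dense union in $\R^d$, with the following property. For every block of order $t$ and every choice of vertices at its two ends, one and the same path is the heaviest throughout each region.

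Recall that $N$ hyperplanes cut $\R^d$ into at most $(1+N)^d$ regions. For $t=0$ it suffices to compare parallel edges, which uses at most $\sum_{k<n}\|Z_k\|^2$ hyperplanes. Now fix a region of order $t$. Across a block of order $t+1$ with given ends there are at most $d$ candidates for the heaviest path, one for each middle vertex. Comparing them, for all blocks and ends, cuts the region by at most $nd^4$ hyperplanes.

For $t=\lceil\log_2n\rceil$ there is a single block, and each region selects $d^2$ paths. An extremal floor is the unique maximiser in its tower for an open set of $v$. It is therefore selected by some region.
\end{proof}

\subsection{Growth of subspaces}
Fix $1\leq k<g$. The first lemma follows Furstenberg's classical argument for stationary measures.

\begin{lemma}\label{transverse}
For every $k$-plane $W\subset H$ we have $\PP(W\cap F_k\neq0)=0$.
\end{lemma}

\begin{proof}
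Let $\xi(\lambda)$ be the line of $\Lambda^kH$ representing $F_k(\lambda)^\perp$, so that $\xi(\sigma^n\lambda)=B_n\xi(\lambda)$. The condition $W\cap F_k\neq0$ is equivalent to $W^\perp\cap F_k^\perp\neq0$. It says that $\xi$ lies in a certain hyperplane $Y_W$.

Suppose the lemma fails. Consider the subspaces $Y$ which are contained in some $Y_W$ and have positive mass $\PP(\xi\subset Y)$. Call those of least dimension \emph{minimal}. Two distinct minimal subspaces intersect in mass zero, so at most one has mass greater than $1/2$.

Let $Y$ be minimal. By martingale convergence there are cylinders on which the conditional probability of $\{\xi\subset Y\}$ is arbitrarily close to $1$. By (F1), the corresponding minimal subspaces $B_nY$ have mass arbitrarily close to $1$. Hence there is a minimal $Y_1$ of mass $1$.

For every cylinder, $B_nY_1$ also has mass $1$ and so equals $Y_1$. For every loop $\gamma$ at $\pi$, including the trivial one, $\gamma_*\gamma$ is a concatenation of return loops. Thus $Y_1$ is invariant under the matrices of all loops. It contains a line representing an isotropic $k$-plane, and it lies in some $Y_W$. This contradicts (F3).
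\end{proof}

\begin{lemma}\label{growth}
Let $\cV_n$ be a finite family of $k$-planes of $H$ which depends only on the first $n$ loops. Suppose that $\#\cV_n\leq e^{o(n)}$ almost surely. Let $\tau>0$ and $m=\lfloor\tau n\rfloor$. Then almost surely
$$\log\Jac(B_{n,n+m}|_W)\geq\Theta_km-o(n)\qquad\text{uniformly in }W\in\cV_n .$$
\end{lemma}

\begin{proof}
Let $\vartheta(W,\lambda)\in[0,1]$ be the Jacobian of the projection $W\to H/F_k(\lambda)$. It is continuous in $W$. By Lemma~\ref{transverse}, Fatou's lemma and compactness of the Grassmannian, $\sup_W\PP(\vartheta(W,\cdot)<t)\to0$ as $t\to0$. Moreover $\Jac(B_M|_W)$ is at least $\vartheta(W,\lambda)$ times the Jacobian of $B_M$ on $H/F_k$. So for fixed small $\epsilon>0$, \eqref{oseledets} gives
$$\rho_M:=\sup_W\PP\big(\log\Jac(B_M|_W)<(\Theta_k-\epsilon)M\big)\longrightarrow0\qquad(M\to\infty).$$

Cut $[n,n+m)$ into $N=\lfloor m/M\rfloor$ blocks of length $M$ and a remainder. Call the block $[i,i+M)$ \emph{bad} for $W$ if the log-Jacobian of $B_{i,i+M}$ on $B_{n,i}W$ is less than $(\Theta_k-\epsilon)M$. Given the first $i$ loops, this has probability at most $C\rho_M$ by (F1). Given the first $n$ loops, the probability that $W$ has at least $\epsilon N$ bad blocks is therefore at most $2^N(C\rho_M)^{\epsilon N}$. Fix $M$ so large that this is at most $e^{-2N}$.

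The event that $\#\cV_n\leq e^N$ and some $W\in\cV_n$ has at least $\epsilon N$ bad blocks has probability at most $e^{-N}$. This is summable in $n$. So almost surely, for large $n$, every $W\in\cV_n$ has fewer than $\epsilon N$ bad blocks.

The bad blocks and the remainder then contain at most $\epsilon m+M$ steps. Step $i$ lowers the log-Jacobian by at most $z_i=k\log\|Z_i^{-1}\|$. Hence
$$\log\Jac(B_{n,n+m}|_W)\geq(\Theta_k-\epsilon)\big((1-\epsilon)m-M\big)-\epsilon^{-1/2}(\epsilon m+M)-\sum_{i=n}^{n+m-1}(z_i-\epsilon^{-1/2})^+ .$$
By the ergodic theorem the last sum is $m\int(z_0-\epsilon^{-1/2})^+d\PP+o(n)$. Let $\epsilon\to0$ along a sequence.
\end{proof}

\subsection{Maxima of Birkhoff sums are sharp}

\begin{proposition}\label{sharp}
For almost every $\lambda$ and every $1\leq k<g$ there is $v_k\in F_k\setminus F_{k+1}$ with the following property. For every $0<a<\theta_{k+1}/\theta_1$ there is $L_0$ such that, if $v=\pm v_k$ and $j_0$ maximises $\langle\bc_j,v\rangle$ in a tower of any level, then in that tower
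$$\langle\bc_j-\bc_{j_0},v\rangle\leq-|j-j_0|^a\qquad\text{whenever }|j-j_0|\geq L_0 .$$
\end{proposition}

\begin{proof}
Since $v_0\notin F_1$, there is a rational subspace $V\subset H$ of dimension $k+1$ which contains $v_0$ and is a complement of $F_{k+1}$. Let $v_k$ span the line $V\cap F_k$. There are countably many rational subspaces. So we may fix $V$ and argue almost surely on the event that it is a complement of $F_{k+1}$.

\vspace{1mm}
\emph{Step 1: the possible ties.} Put $q_n=\max_\alpha q^n_\alpha$. Let $\mathbf t_\alpha$ be the $\alpha$-th row of $B_{n-1}$; it counts the visits of the whole tower $(n-1,\alpha)$. Let $\mathcal E_n$ be the set of vectors
$$\bc=\bc''-\bc'+\sum_\alpha m_\alpha\mathbf t_\alpha$$
which have non-negative entries adding up to at least $q_{n-1}$. Here $\bc',\bc''$ are vectors of extremal floors of level $n-1$, and the $m_\alpha$ are integers with $0\leq m_\alpha\leq6q_n/q^{n-1}_\alpha$. This set depends only on the first $n$ loops. By Lemma~\ref{extremal}, $\#\mathcal E_n\leq e^{o(n)}$ almost surely.

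\vspace{1mm}
\emph{Step 2: there are no near ties.} We claim that almost surely
\begin{equation}\label{noties}
|\langle\bc,v_k\rangle|\geq e^{\theta_{k+1}n-o(n)}\qquad\text{uniformly in }\bc\in\mathcal E_n .
\end{equation}
Since $\langle\bc,v_0\rangle\geq q_{n-1}>0$, the space $W_\bc=\{w\in V:\langle\bc,w\rangle=0\}$ has dimension $k$. Apply Lemma~\ref{growth} to $\cV_n=\{B_nW_\bc:\bc\in\mathcal E_n\}$, for all rational $\tau>0$.

If \eqref{noties} fails, then for some such $\tau$ and infinitely many $n$ there is $\bc\in\mathcal E_n$ with $|\langle\bc,v_k\rangle|\leq e^{(\theta_{k+1}-\tau\theta_1)n}$. Put
$$w=v_k-tv_0\in W_\bc,\qquad t=\frac{\langle\bc,v_k\rangle}{\langle\bc,v_0\rangle},\qquad\text{so that}\qquad |t|\leq e^{(\theta_{k+1}-(1+\tau)\theta_1)n+o(n)}.$$
With $m=\lfloor\tau n\rfloor$, we obtain $\|B_nw\|=e^{\theta_{k+1}n+o(n)}$ and $\|B_{n+m}w\|\leq e^{\theta_{k+1}(n+m)+o(n)}$. So $B_nW_\bc$ contains a vector which $B_{n,n+m}$ expands by at most $e^{\theta_{k+1}m+o(n)}$. Complete it to an orthogonal basis of $B_nW_\bc$. Then \eqref{oseledets} gives
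$$\log\Jac(B_{n,n+m}|_{B_nW_\bc})\leq(\Theta_{k-1}+\theta_{k+1})m+o(n).$$
As $\theta_{k+1}<\theta_k$, this contradicts Lemma~\ref{growth}.

\vspace{1mm}
\emph{Step 3: conclusion.} Let $|j-j_0|$ be large, and choose $n$ with $3q_{n-1}\leq|j-j_0|<3q_n$. Our tower has level at least $n$, so it is a concatenation of passages through towers of level $n-1$. In the passages containing $j$ and $j_0$, choose positions $j'$ and $j_0'$ which maximise the Birkhoff sum of $v$ over that passage and lie in extremal floors of level $n-1$. Then $j_0'$ is again a maximiser for the whole tower, and $q_{n-1}\leq|j'-j_0'|\leq5q_n$. Thus one of $\pm(\bc_{j'}-\bc_{j_0'})$ belongs to $\mathcal E_n$, and by \eqref{noties}
$$\langle\bc_j-\bc_{j_0},v\rangle\leq\langle\bc_{j'}-\bc_{j'_0},v\rangle=-|\langle\bc_{j'}-\bc_{j_0'},v_k\rangle|\leq-e^{\theta_{k+1}n-o(n)}.$$
Since $|j-j_0|\leq e^{\theta_1n+o(n)}$, the proposition follows.
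\end{proof}

\subsection{Proof of Theorem \ref{denjoy}}
Let $u=U(\log\D T)$. If $u=0$, then Lemma~\ref{shadow} and \eqref{zorich} give $\|\log\D T^j\|_\infty=O(j^\epsilon)$ for all $\epsilon>0$. Conversely, this bound makes the special Birkhoff sums subexponential, so $u=0$. We therefore have to prove that
\begin{equation}\label{criterion}
T\text{ is topologically conjugate to }T_0\iff U(\log\D T)=0 .
\end{equation}
Lemma~\ref{mesh} gives the implication from right to left.

Suppose $u\neq0$. Passing to an induced map preserves conjugacy, bounded variation and the exponential growth of special Birkhoff sums. So we may assume that $T_0$ is a typical point of $\Delta_*$. Then $u\in F_k\setminus F_{k+1}$ for some $0\leq k<g$. Write $u=tv+u'$ with $t>0$, $v=\pm v_k$ and $u'\in F_{k+1}$. By Lemma~\ref{shadow},
$$\|S_n(\log\D T-tv)\|_\infty\leq e^{\theta'n+o(n)},\qquad\theta'=\max(\theta_{k+2},0)<\theta_{k+1}.$$
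If $k=0$, the term $tB_nv$ dominates on every $I_\alpha^n$. So for large $n$ either $\D T_n>1$ everywhere or $\D T_n<1$ everywhere. This is impossible for a bijection of $I^n$.

Hence $k\geq1$. Choose $\theta'/\theta_1<a'<a<\theta_{k+1}/\theta_1$. By \eqref{zorich}, the Birkhoff sums of $\log\D T-tv$ of length $L$ are $O(L^{a'})$. Consider any tower, with floors $J_j$, and take $j_0$ as in Proposition~\ref{sharp}. By the mean value theorem,
$$\sum_j\frac{|J_j|}{|J_{j_0}|}\leq\sum_j\exp\big(t\langle\bc_j-\bc_{j_0},v\rangle+C|j-j_0|^{a'}\big)\leq C',$$
where $C'$ does not depend on the tower. At each level some tower has measure at least $1/d$, and so contains a floor of length at least $1/(dC')$. Thus $T$ is not conjugate to $T_0$. \qed

\section{Rigidity theorems}

\subsection{The cohomological equation}
We use the following form of the Gottschalk--Hedlund theorem \cite[Corollary 3.6]{MMY12}. If a piecewise continuous $f$ has uniformly bounded Birkhoff sums over an IET $T_0$ without connection, then $f=\psi\circ T_0-\psi$ for some $\psi\in\cC^0([0,1])$. We write $\psi_f$ for the unique such function vanishing at $0$.

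\begin{lemma}\label{cohomological}
Let $0<c<\theta$, and let $f$ be piecewise continuous over $T_0$ with $|f|_{-c}<\infty$, $\partial f=0$ and $Uf=0$. Then $\psi_f$ exists, and $\sup_{I^n}|\psi_f|\leq C_c\,e^{-cn/2}|f|_{-c}$ for all $n\geq0$.
\end{lemma}

\begin{proof}
Apply \eqref{zorich} to the $n$-th induced map. By Lemma~\ref{shadow}, the Birkhoff sums of $S_nf$ over this map are bounded by $2\sum_{k\geq n}\|Z_k\|\|S_kf\|_\infty\leq C_ce^{-cn/2}|f|_{-c}$. For $n=0$ this gives the existence of $\psi_f$. In general it bounds $\psi_f$ along the orbit of $0$ under the induced map, which is dense in $I^n$.
\end{proof}

\subsection{Convergence of renormalisations and $\cC^{1+\delta}$-rigidity}
Theorem~\ref{rigidity} follows from \eqref{criterion} and the next statement.

\begin{proposition}\label{linearisation}
Let $T_0$ be tame and $r>2$. Let $T\in\cX^r_0$ be conjugate to $T_0$ by a homeomorphism $h$, and assume $U(\log\D T)=0$. Then the conclusions of Theorem~\ref{rigidity} hold.
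\end{proposition}

\begin{proof}
All constants below depend only on $T_0$, $r$ and a bound for $\|\log\D T\|_{\cC^{r-1}}$. The non-linearity $\eta_T=\D\log\D T$ is piecewise H\"older. It has mean zero because the boundary vanishes. Since $\D(S_n\log\D T)=L_n\eta_T$, Proposition~\ref{mixing} gives
$$\osc_n\log\D T\leq\|L_n\eta_T\|_{L^1}\leq Ce^{-cn},$$
and we may take $c<\theta$. So Lemma~\ref{cohomological} applies to $f=(\log\D T)\circ h$.

The measure $e^{-\psi_f\circ h^{-1}}dx$ is $T$-invariant. By unique ergodicity it is proportional to the image of Lebesgue measure under $h$. Therefore $h$ is a $\cC^1$-diffeomorphism, with $\D h=e^{\psi_f}/\int e^{\psi_f}$. In particular $\Lip f\leq C$.

Let $x,y$ lie in the same floor of level $n$ of $T_0$. Summing the cohomological equation down the tower gives
$$|\psi_f(x)-\psi_f(y)|\leq2\sup_{I^n}|\psi_f|+\|B_n\|\,\Lip f\,|x-y|\leq Ce^{-cn/2}+C\|B_n\|\,|x-y| .$$
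By continuity the last bound also holds for adjacent floors, with $2C$ in place of $C$. Since $Z_n$ is positive, floors of level $n$ have length at least $|I^{n+1}|\geq\|B_{n+1}\|^{-1}$.

Choose $M$ with $\|B_n\|\leq e^{Mn}$ for $n\geq1$. Given nearby $x\neq y$, take the largest $n$ with $|x-y|\leq e^{-2M(n+1)}$. Then $x$ and $y$ lie in equal or adjacent floors of level $n$. We obtain $|\psi_f(x)-\psi_f(y)|\leq C|x-y|^\delta$ with $\delta=\min(c/(4M),1/2)$.
\end{proof}

\section{$\cC^1$-regularity of $\cK$}

We prove Theorem~\ref{manifold}. In this section $r\geq3$, and intervals and towers are those of the tame IET $T_0$.

\subsection{The conjugacy equation}
Let $\cB$ be the space of piecewise Lipschitz functions of the form $f=\psi_f\circ T_0-\psi_f$ with $\psi_f$ continuous. Such functions satisfy $\partial f=0$ and $Uf=0$. For $f\in\cB$ let $\nu_f$ be the probability proportional to $e^{\psi_f}dx$, and put $h_f(x)=\nu_f([0,x])$ and $\lambda_\alpha(f)=\nu_f(I_\alpha)$. For $p\in P$ and $x\in I_\alpha$ put
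$$y_f(x)=\frac{h_f(x)-h_f(u_\alpha)}{\lambda_\alpha(f)},\qquad N(p,f)(x)=p_\alpha(y_f(x)).$$
The GIET $T^f=h_fT_0h_f^{-1}$ satisfies $(\log\D T^f)\circ h_f=f$. Hence, in the coordinates of \S\ref{coordinates},
\begin{equation}\label{equation}
\cK=\{(\lambda(f),p):\ p\in P,\ f\in\cB,\ N(p,f)=f\}.
\end{equation}

Let $T_{(i)}\in\cK$ converge to $T\in\cX^r_0$. The Birkhoff sums of $\log\D T_{(i)}$ are bounded, so Proposition~\ref{linearisation} applies. The corresponding functions $\psi_{f_i}$ are therefore bounded in some $\cC^\delta$. Any uniform limit of a subsequence solves \eqref{equation} for $T$, and the conjugacy is unique. This proves that \emph{$\cK$ is closed and that $\psi_f\in\cC^0$ depends continuously on $T\in\cK$}.

Now fix $T_*\in\cK$, with data $(p_*,f_*)$. Choose $A$ such that $\Lip N(p,f)\leq A-1$ whenever $\|p-p_*\|\leq1$ and $\|\psi_f-\psi_{f_*}\|_\infty\leq1$. Define the convex set
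$$\cD=\{f\in\cB:\ \|\psi_f-\psi_{f_*}\|_\infty\leq1,\ \Lip f\leq A\}.$$
The maps $T^f$, $f\in\cD$, satisfy the hypotheses of Proposition~\ref{mixing} uniformly. Let $\EE^f_k$ be the conditional expectation given $b_k$ for the measure $\nu_f$. Transporting by $h_f$, we get $c\in(0,\theta)$ such that
\begin{equation}\label{mix}
\|\EE^f_kG-\nu_f(G)\|_{L^1(\nu_f)}\leq Ce^{-ck}\|G\|_{BV}\qquad(f\in\cD).
\end{equation}

On $I_\alpha$ we have $dN(p,f)=\eta\,d\nu_f$, where $\eta=(p_\alpha'\circ y_f)/\lambda_\alpha(f)$. Here $\|\eta\|_{BV}\leq C\|p\|$, and $\nu_f(\eta)=0$ because $\partial p=0$. For $J=[x,x']\subset I^n_\beta$ put $\widehat J=b_n^{-1}(J)$. Then
\begin{equation}\label{strip}
S_nN(p,f)(x')-S_nN(p,f)(x)=\int_{\widehat J}\eta\,d\nu_f .
\end{equation}
In the integral we may replace $\eta$ by $\EE^f_n\eta$, so \eqref{mix} gives the strong bound
\begin{equation}\label{strong}
|N(p,f)|_{-c}\leq C\|p\|\qquad(p\in P,\ f\in\cD).
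\end{equation}

\subsection{The linearised equation}
In this subsection, constants are uniform over $f\in\cD$ and $\|p-p_*\|\leq1$.

\begin{lemma}\label{covariance}
There is $\epsilon\in(0,\theta)$ with the following property. Let $G$ be the indicator of an interval, or a function $\eta\mathbf 1_{\widehat J}$ as above, of any level $n$. Then for all $\varphi\in\cB$ and $m\geq0$,
$$|\Cov_{\nu_f}(G,\psi_\varphi\circ b_m)|\leq Ce^{-\epsilon m}|\varphi|_\epsilon .$$
\end{lemma}

\begin{proof}
Choose $M\geq c$ with $\|B_n\|\leq Ce^{Mn}$, and put $\epsilon=c^2/(8M)$. We first show that
\begin{equation}\label{uniform}
\|\EE^f_kG-\nu_f(G)\|_{L^1(\nu_f)}\leq Ce^{-4\epsilon k}\qquad\text{for all }k.
\end{equation}
For an interval this follows from \eqref{mix}. Let $G=\eta\mathbf 1_{\widehat J}$. For $k\leq n$ we have $\EE^f_kG=\mathbf 1_{\widehat J}\,\EE_k^f\eta$, and for $k\geq n$ we have $\EE^f_kG=\EE^f_k\EE^f_nG$. So the left side of \eqref{uniform} is at most $Ce^{-c\min(k,n)}$. It is also at most $Ce^{Mn-ck}$, because $\|G\|_{BV}\leq C\|B_n\|$. Use the first bound if $n\geq ck/(2M)$ and the second otherwise.

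Since $\psi_\varphi\circ b_k\to\psi_\varphi(0)=0$ uniformly,
$$\psi_\varphi\circ b_m=\sum_{k\geq m}(\psi_\varphi\circ b_k-\psi_\varphi\circ b_{k+1}).$$
The $k$-th term is a function of $b_k$. It is a sum of at most $\|Z_k\|$ values of $S_k\varphi$, so it is bounded by $Ce^{3\epsilon k}|\varphi|_\epsilon$ by Lemma~\ref{shadow}. By \eqref{uniform} its covariance with $G$ is at most $Ce^{-\epsilon k}|\varphi|_\epsilon$.
\end{proof}

Our weak norm is $|\cdot|_\epsilon$. Note that for every $m$
\begin{equation}\label{interpolation}
|\varphi|_\epsilon\leq C_m\|\varphi\|_\infty+e^{-\epsilon m}|\varphi|_0 .
\end{equation}
The piecewise continuous functions of finite weak norm form a Banach space. Let $\cW$ be the closure in it of the piecewise Lipschitz functions with zero boundary. Then $Q=\mathrm{Id}-U$ is a bounded projection of $\cW$ onto $\cW_0=\cW\cap\ker U$, which has codimension $g$ and contains $\cB$.

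The subspace $N(P,f_*)$ is dense in $\cW$. Indeed, a Lipschitz function on $[0,1]$ is a limit in variation of smooth functions with the same endpoint values, and composition with $y_{f_*}$ preserves variation. So $QN(P,f_*)$ is dense in $\cW_0$. It is contained in $\cB$ by \eqref{strong} and Lemma~\ref{cohomological}.

For $\varphi\in\cB$, let a dot denote the derivative along $f+t\varphi$ at $t=0$. Then
$$\dot h(x)=\Cov_{\nu_f}(\mathbf 1_{[0,x]},\psi_\varphi).$$
The number $\dot\lambda_\alpha$ is the increment of $\dot h$ over $I_\alpha$, and on $I_\alpha$
$$\dot y=\frac{\dot h-\dot h(u_\alpha)-y_f\dot\lambda_\alpha}{\lambda_\alpha(f)},\qquad K_{p,f}\,\varphi:=\dot N=(p'_\alpha\circ y_f)\,\dot y .$$
The function $K_{p,f}\varphi$ is piecewise $\cC^1$ and vanishes at the ends of the $I_\alpha$, so it lies in $\cW$.

\begin{proposition}\label{compact}
The maps $\varphi\mapsto\dot h$ and $K_{p,f}$ extend to compact operators $\cW_0\to\cC^0([0,1])$ and $\cW_0\to\cW$. These operators and $N(\cdot,f):P\to\cW$ depend continuously, in operator norm, on $(p,\psi_f)\in P\times\cC^0$.
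\end{proposition}

\begin{proof}
In the formula for $\dot h$, replace $\psi_\varphi$ by $\psi_\varphi-\psi_\varphi\circ b_m$, which is bounded by $\|B_m\|\|\varphi\|_\infty$. The resulting operator sends the unit ball to a bounded set of Lipschitz functions, and it is norm-continuous in $\psi_f$. By Lemma~\ref{covariance} it is within $Ce^{-\epsilon m}$ of $\varphi\mapsto\dot h$. This proves the assertions about $\dot h$. Those about $K_{p,f}$ and $N(\cdot,f)$ follow when the target is given the supremum norm.

By \eqref{interpolation}, it remains to bound these two operators uniformly when the target is given the norm $|\cdot|_0$. For $N(\cdot,f)$ use \eqref{strong}. For $K_{p,f}$, differentiate \eqref{strip}:
$$S_n\dot N(x')-S_n\dot N(x)=\int_{\widehat J}\dot\eta\,d\nu_f+\Cov_{\nu_f}(\eta\mathbf 1_{\widehat J},\psi_\varphi),\qquad\dot\eta=\frac{(p''_\alpha\circ y_f)\,\dot y-\eta\dot\lambda_\alpha}{\lambda_\alpha(f)} .$$
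Since $r\geq3$, we have $\|\dot\eta\|_\infty\leq C\|\dot h\|_\infty\leq C|\varphi|_\epsilon$. The covariance is at most $C|\varphi|_\epsilon$ by Lemma~\ref{covariance} with $m=0$.
\end{proof}

Integrating along the segment $(p_t,f_t)$ between two points $(p_0,f_0)$ and $(p_1,f_1)$ of our domain gives
\begin{equation}\label{meanvalue}
N(p_1,f_1)-N(p_0,f_0)=\int_0^1\big(N(p_1-p_0,f_t)+K_{p_t,f_t}(f_1-f_0)\big)\,dt .
\end{equation}
This holds pointwise, and hence in $\cW$ because the integrand is continuous there. The same kind of formula holds for $\lambda(f)$. Write $K_*=K_{p_*,f_*}$.

\begin{lemma}\label{linear}
\begin{enumerate}
\item The map $(\dot p,\varphi)\mapsto N(\dot p,f_*)+K_*\varphi-\varphi$ sends $P\times\cW_0$ onto $\cW$.
\item If $\varphi\in\cW_0$ satisfies $K_*\varphi=\varphi$ and $\dot\lambda=0$, then $\varphi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $K_*$ is compact, the range of $\varphi\mapsto K_*\varphi-\varphi$ is closed and of finite codimension. So the range of our map is closed. It also contains the dense subspace $N(P,f_*)$.

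(2) For $x\leq x'$ in $\overline{I_\alpha}$, with $T_0$ extended by continuity, we have $h_f(T_0x')-h_f(T_0x)=\int_x^{x'}e^fd\nu_f$. Differentiate at $f_*$ and integrate by parts, using $df_*=\eta\,d\nu_{f_*}$:
$$\Big[\dot h\circ T_0-e^{f_*}\dot h\Big]_x^{x'}=\int_x^{x'}e^{f_*}(\varphi-\eta\dot h)\,d\nu_{f_*}.$$
This holds for $\varphi\in\cB$, and by density for all $\varphi\in\cW_0$.

Under our hypotheses $\dot h$ vanishes at the ends of every $I_\alpha$, and so $\varphi=K_*\varphi=\eta\dot h$. Thus $\dot h\circ T_0-e^{f_*}\dot h$ is constant on $\overline{I_\alpha}$. The constant is the value of $\dot h$ at both ends of $T_0I_\alpha$. These intervals tile $[0,1)$ and $\dot h(0)=0$, so all the constants vanish. Hence $\dot h$ vanishes along the orbit of $0$, which is dense. Therefore $\dot h=0$ and $\varphi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{manifold}}
The map $N$ is not defined on an open subset of $P\times\cW_0$, so we cannot quote the implicit function theorem directly. We first reduce to finitely many equations.

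\vspace{1mm}
\emph{Step 1: a contraction.} The operator $QK_*$ on $\cW_0$ is compact. By Riesz theory there is a finite-rank operator $F$ such that $QK_*-F$ has spectral radius less than $1/4$. Choose an equivalent norm $\|\cdot\|_*$ on $\cW_0$ for which $\|QK_*-F\|_*<1/4$. After a small perturbation of $F$, we may assume that its range $E$ lies in the dense subspace $QN(P,f_*)$. Then $\Lip$ and $|\cdot|_{-c}$ are finite on $E$.

By \eqref{strong} there is $R$ with $|QN(p,f)|_{-c}\leq R-1$ for $f\in\cD$ and $\|p-p_*\|\leq1$. The set
$$\Sigma_\rho=\{f\in\cW_0:\ \|f-f_*\|_*\leq\rho,\ \Lip f\leq A,\ |f|_{-c}\leq R\}$$
is closed and convex in $\cW_0$, and contains $f_*$. By Lemma~\ref{cohomological} it lies in $\cB$. Interpolating between $|\cdot|_\epsilon$ and $|\cdot|_{-c}$, we get for $f,f'\in\Sigma_\rho$
$$\|\psi_f-\psi_{f'}\|_\infty\leq C|f-f'|_{-c/2}\leq CR^{1-a}\|f-f'\|_*^{a},\qquad a=\frac{c}{2(c+\epsilon)} .$$
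So $f\mapsto\psi_f$ is continuous on $\Sigma_\rho$, and $\Sigma_\rho\subset\cD$ for small $\rho$. For $z\in E$ define
$$\Phi_{p,z}(f)=QN(p,f)-F(f-f_*)+z .$$

Take $\rho$ small, and then $(p,z)$ close to $(p_*,0)$. By Proposition~\ref{compact}, $\|QK_{p,f}-F\|_*\leq1/2$ for $f\in\Sigma_\rho$. By \eqref{meanvalue}, $\Phi_{p,z}$ is then $\frac12$-Lipschitz on $\Sigma_\rho$. It also maps $\Sigma_\rho$ into itself. Indeed, the first constraint is preserved because $\Phi_{p_*,0}(f_*)=f_*$. The other two are preserved because $z-F(f-f_*)$ is a small vector of the finite-dimensional space $E$.

So $\Phi_{p,z}$ has a unique fixed point $f(p,z)\in\Sigma_\rho$, which is a Lipschitz function of $(p,z)$. By \eqref{meanvalue} and Proposition~\ref{compact}, its increments satisfy
$$(\mathrm{Id}-QK_{p,f}+F)\,\Delta f=QN(\Delta p,f)+\Delta z+o(\|\Delta p\|+\|\Delta z\|).$$
The operator on the left is invertible, and the operators on both sides depend continuously on $(p,z)$. Therefore $f(p,z)$ is of class $\cC^1$ with values in $\cW_0$. By \eqref{meanvalue} and its analogue, $N(p,f(p,z))\in\cW$ and $\lambda(f(p,z))$ are also of class $\cC^1$.

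\vspace{1mm}
\emph{Step 2: the remaining equations.} With $f=f(p,z)$, the map
$$\Xi(p,z)=N(p,f)-f=UN(p,f)+F(f-f_*)-z$$
is of class $\cC^1$ and takes values in $E^u_0\oplus E$. We claim that it is a submersion at $(p_*,0)$. Given $w\in E^u_0\oplus E$, Lemma~\ref{linear}(1) provides $(\dot p,\varphi)$ with $N(\dot p,f_*)+K_*\varphi-\varphi=w$. Put $\dot z=F\varphi-Qw\in E$. Then
$$(\mathrm{Id}-QK_*+F)\varphi=QN(\dot p,f_*)+\dot z,$$
so $\D f(\dot p,\dot z)=\varphi$ and $\D\Xi(\dot p,\dot z)=w$. Thus near $(p_*,0)$ the set $\mathcal Z=\Xi^{-1}(0)$ is a $\cC^1$-submanifold of $P\times E$ of codimension $g+\dim E$.

\vspace{1mm}
\emph{Step 3: the embedding.} By \eqref{equation}, the $\cC^1$ map $\iota(p,z)=(\lambda(f(p,z)),p)$ sends $\mathcal Z$ into $\cK$. Suppose that a vector $(\dot p,\dot z)$ tangent to $\mathcal Z$ at $(p_*,0)$ lies in the kernel of $\D\iota$. Then $\dot p=0$, and $\varphi=\D f(0,\dot z)$ satisfies $K_*\varphi=\varphi$, $\dot\lambda=0$ and $\dot z=F\varphi$. By Lemma~\ref{linear}(2), $\dot z=0$. So $\D\iota$ is injective.

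The projection $\mathcal Z\to P$ is Fredholm of index $-g$. Hence $\iota$ has index $-g-(d-1)$ as a map to $\Delta\times P$, and index $-(g-1)-(d-1)$ as a map to the hypersurface $\cX^r_0$. Therefore $\iota$ embeds a neighbourhood of $(p_*,0)$ in $\mathcal Z$ as a $\cC^1$-submanifold of $\cX^r_0$ of codimension $(d-1)+(g-1)$.

It remains to see that this submanifold contains every point of $\cK$ near $T_*$. Let a sequence in $\cK$, with data $(p_i,f_i)$, tend to $T_*$. We have seen that $\psi_{f_i}\to\psi_{f_*}$ uniformly. Since $f_i=N(p_i,f_i)$ and $Uf_i=0$, for large $i$ we have $f_i\in\cD$ and $|f_i|_{-c}\leq R$. By \eqref{interpolation}, $f_i\to f_*$ in $\cW_0$. So $f_i\in\Sigma_\rho$ for large $i$, and it is the fixed point of $\Phi_{p_i,z_i}$ with $z_i=F(f_i-f_*)\to0$. Hence $(p_i,z_i)\in\mathcal Z$, and our sequence is $\iota(p_i,z_i)$. \qed

\subsection{Simple deformations}\label{simple}
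A \emph{simple deformation} of $T_0$ is a GIET with the same intervals which coincides with $T_0$ near their endpoints. To obtain Problem 1 of \cite{MMY12} in its original form, we check that these deformations are transverse to $\cK$ at $T_0$.

At $T_0$ we have $p_*=0$, $f_*=0$ and $K_*=0$. A tangent vector to $\cX^r_0$ is a pair $(\ell,\varphi)$, where $\ell$ is the variation of the lengths and $\varphi=N(\dot p,0)$. It is subject to $\sum\ell_\alpha=0$, $\int\varphi=0$ and $\partial\varphi=0$. By the proof above, the tangent space of $\cK$ is the kernel of the finite-rank map
$$\Psi(\ell,\varphi)=\big(U\varphi,\ \ell-\dot\lambda(Q\varphi)\big),$$
which is continuous for the $BV$-norm of $\varphi$.

The points $0$, $1$ and the interior singularities of $T_0$ and $T_0^{-1}$ are $2d$ distinct points. Given $(\ell,\varphi)$, we can therefore find a smooth $w$, vanishing at $0$ and $1$, such that
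\begin{itemize}
\item the increment of $w$ is $\ell_\alpha$ over $I_\alpha$ and $\ell_\alpha+\int_{I_\alpha}\varphi$ over $T_0I_\alpha$;
\item $\D w\circ T_0-\D w=\varphi$ at both ends of each $I_\alpha$.
\end{itemize}
The last equations link the $2d$ points in $s$ cycles, one for each marked point, and their solvability condition is $\partial\varphi=0$.

Conjugating $T_0$ by $\mathrm{Id}+tw$ produces a vector in $\ker\Psi$. After subtracting it, $\ell=0$, and on each $I_\alpha$ the function $\varphi$ has mean zero and vanishes at both ends. Such a function is a $BV$-limit of smooth functions which have compact support in the interior of each $I_\alpha$ and mean zero on it. These are tangent to simple deformations, so the images of finitely many of them span the range of $\Psi$.

Thus the $\cC^r$-GIETs which coincide with $T_0$ on a fixed, small enough neighbourhood of the endpoints form a submanifold transverse to $\cK$ at $T_0$. Near $T_0$, those which are $\cC^1$-conjugate to $T_0$ form a $\cC^1$-submanifold of it, of codimension $(d-1)+(g-1)=3g-3+s$.

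\end{document}
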